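# Hyperbolicity of graphs of groups with free edge groups and vanishing second L²-Betti number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ split as a finite graph of hyperbolic groups with quasiconvex free edge groups. Suppose that Γ has vanishing second L²-Betti number, or is the fundamental group of a 2-complex with nonpositive immersions. We prove that Γ is hyperbolic if and only if it contains no Baumslag–Solitar group BS(1,d).

## 1. Introduction

Mutanguha [M1], extending Kapovich [K1], proved that the mapping torus of a graph immersion has hyperbolic fundamental group if and only if that group contains no $BS(1,d)$, $d\ge1$. For automorphisms of free groups the corresponding result is due to Bestvina–Feighn [BF] and Brinkmann [B]. The strongest later results for free edge groups that I know of are these.

* Mutanguha [M2] proved the same criterion for HNN extensions of a free group in which one associated subgroup is a free factor. This includes all ascending HNN extensions.
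* A 2026 preprint of OpenAI [O] proves it for one-relator groups (Gersten's conjecture). Its main tool is a "restricted combination theorem" for one HNN extension of a torsion-free hyperbolic group over quasiconvex free subgroups $A,B$. That theorem assumes that conjugates of $A$ and $B$ meet non-cyclically only in the trivial double cosets, and that $A\cap B$ is strongly inert in both $A$ and $B$.

We allow any underlying graph. In the two main cases, (a) and (b) below, we assume nothing about intersections of edge groups.

A combinatorial 2-complex $X$ has *nonpositive immersions* if every compact connected complex $Y$ that immerses in $X$ has $\chi(Y)\le0$ or $\pi_1Y=1$.

**Theorem A.** *Let Γ be the fundamental group of a finite graph of hyperbolic groups whose edge groups are free and quasiconvex in the adjacent vertex groups. Let $\mathcal T$ be the Bass–Serre tree. Assume one of the following.*

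* *(a) $b_2^{(2)}(\Gamma)$ is the sum of the second L²-Betti numbers of the vertex groups. This holds in particular if $b_2^{(2)}(\Gamma)=0$.*
* *(b) Γ is the fundamental group of a 2-complex with nonpositive immersions.*
* *(c) The sum of $\max(\operatorname{rk}\Gamma_p-1,0)$ over the Γ-orbits of reduced paths $p$ of length $n\geq 1$ in $\mathcal T$ is bounded independently of $n$. Here $\Gamma_p$ is the pointwise stabiliser.*

*Then the following are equivalent.*

1. *Γ is hyperbolic.*
2. *Γ contains no $BS(1,d)$ with $d\ge1$.*
3. *There is no relation $\gamma g\gamma^{-1}=g^d$ with $d\ge1$, with $g\ne1$ fixing an edge of $\mathcal T$, and with γ loxodromic on $\mathcal T$.*

A finitely generated subgroup of a free group is *compressed* if it lies in no subgroup of smaller rank. Free factors, retracts and all subgroups of rank at most two are compressed.

**Corollary B.** *Each of the following groups is hyperbolic if and only if it contains no $BS(1,d)$, $d\geq1$.*

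* *(i) The fundamental group of a finite graph of finitely generated free groups that has $b_2^{(2)}=0$ or satisfies (b).*
* *(ii) The group $\langle F,s\mid s^{-1}as=\phi(a),\ a\in A\rangle$, where $F$ is free of finite rank, $A\le F$ is compressed, and $\phi:A\to F$ is any injective homomorphism.*

The groups of [M1] and [M2] are special cases of (ii). So is every group $\langle F,s\mid s^{-1}u_1s=v_1,\ s^{-1}u_2s=v_2\rangle$ with $[u_1,u_2]\ne1\ne[v_1,v_2]$.

The hypotheses of the restricted combination theorem are shown in [O] to imply (c), so Theorem A contains that theorem. Case (a) also gives another proof of Gersten's conjecture, by induction on the Magnus hierarchy: one-relator groups have $b_2^{(2)}=0$ [DL], and Magnus subgroups of hyperbolic one-relator groups are quasiconvex [L]. We do not settle the case of an arbitrary graph of free groups.

**Method and credit.** Non-hyperbolicity produces an invariant measure (§3). Using Jaikin-Zapirain's theorem [J] and a random labelling of $\mathcal T$, we show that this measure is carried by subgroups of bounded total rank (§4). From these we construct an exactly invariant free splitting, which produces a copy of $\mathbb Z^2$ (§§5–7).

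Stationary currents, rank bounds and Brinkmann's theorem are also used in [O], where the rank bound comes directly from the hypotheses. The use of long edges of Stallings graphs follows [M2]. Lemma 2 is a version of an argument of Antolín and Jaikin-Zapirain [AJ]. Our proofs use no result of [M1], [M2] or [O].

## 2. Preliminaries

### The tree

Let $V$ and $E$ be the sets of vertices and oriented edges of $\mathcal T$. Write $o(e)$, $t(e)$ and $\bar e$ for the origin, terminus and reverse of $e$. Fix an invariant orientation $E=E^+\sqcup E^-$. All paths are reduced, and $\Gamma_x$ denotes the stabiliser of $x$. We write $\partial^2K$ for the set of ordered pairs of distinct points of $\partial K$.

We use the following standard facts about quasiconvex subgroups $H,K$ of a hyperbolic group $G$ (see [GMRS]).

* $H\cap K$ is quasiconvex, and $\partial(H\cap K)=\partial H\cap\partial K$.
* $H\cap gKg^{-1}$ is infinite for only finitely many double cosets $HgK$.
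* A compact subset of $\partial^2G$ meets $g\,\partial^2K$ for only finitely many cosets $gK$.

In particular, $\Gamma_p$ is free of finite rank for every finite edge path $p$.

Choose Cayley trees $T_e=T_{\bar e}$ for the groups $\Gamma_e$, equivariantly, and let $\|g\|_e$ denote translation length in $T_e$. By quasiconvexity there is $C\geq1$ such that $\|g\|_e\le C\|g\|_{e'}$ whenever $g$ fixes adjacent edges $e,e'$.

Call $(g,\gamma)$ a *BS-pair* if it satisfies a relation as in (3). Note that if $e_0,\dots,e_k$ is a path, $k\ge1$, and $\gamma e_0=e_k$, then γ is loxodromic and its axis contains the path.

**Lemma 1.** *(i) A BS-pair generates $BS(1,d)$.*

*(ii) Let $e$ lie on the axis of a loxodromic γ, and let $1\ne g\in\Gamma_e$. If $\gamma g^a\gamma^{-1}=g^b$ with $ab\ne0$, then Γ has a BS-pair.*

*Proof.* (i) Every element of $BS(1,d)$ can be written as $\gamma^{-i}g^j\gamma^k$. If it is trivial in Γ, then $\gamma^{i-k}=g^j$ is elliptic, so $i=k$ and $j=0$.

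(ii) Let $c$ generate the maximal cyclic subgroup of $\Gamma_e$ containing $g$. Suppose $c$ fixes $\gamma^{\pm1}e$ for one choice of sign. Then $\gamma^{\mp1}c\gamma^{\pm1}$ lies in $\Gamma_e$ and shares a nontrivial power with $c$, so it is a power of $c$. Thus $(c,\gamma^{\mp2})$ is a BS-pair.

Otherwise the fixed tree of $c$ meets the axis exactly in $e$. Then $c$ and $\gamma^2c\gamma^{-2}$ have disjoint fixed trees, so their product is loxodromic. It commutes with a nontrivial common power of the two elements. ∎

Thus (2) implies (3). It is well known that (1) implies (2). It remains to prove that (3) implies (1).

### Three quoted theorems

Let Γ act geometrically on a tree of spaces over $\mathcal T$ with edge spaces $T_e$. A *ρ-section* over a path $e_{-m},\dots,e_m$ is a sequence of vertices $x_i\in T_{e_i}$ with consecutive distances at most ρ.

**Combination theorem [BF].** *Suppose there is $m\geq1$ such that for every ρ there is $H$ with the following property. Any two ρ-sections $x,y$ over the same path $e_{-m},\dots,e_m$ with $d(x_0,y_0)\ge H$ satisfy*
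$$\max_\pm d(x_{\pm m},y_{\pm m})\ge2\,d(x_0,y_0),$$
*where these distances are measured in the edge spaces. Then Γ is hyperbolic.*

**Brinkmann's theorem [B].** *If an automorphism φ of a finitely generated free group $K$ has no nontrivial periodic conjugacy class, then there are $N\geq1$ and $\lambda>1$ with $\lambda|g|\le\max(|\phi^Ng|,|\phi^{-N}g|)$ for all $g\in K$.*

A *current* is a $K$-invariant Radon measure on $\partial^2K$. Brinkmann's inequality passes to translation lengths by taking powers. It then passes to lengths of currents, by continuity and the density of rational currents [K2]. So such a φ fixes no nonzero current.

The *rank* of a morphism of Hilbert modules is the von Neumann dimension of the closure of its image.

**Jaikin-Zapirain's theorem [J].** *Let $H\ne1$ be a finitely generated subgroup of a finitely generated free group $F$. There is a finitely generated $L$ with $H\le L\le F$ such that $H_1(H;\ell^2F)\to H_1(F;\ell^2F)$ has rank $\operatorname{rk}L-1$.*

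To match this with [J], take $L$ to be the L²-closure of $H$, which exists by [J, Theorem 1.1]. It has least rank among the subgroups containing $H$, so it is L²-independent by [J, Corollary 1.2]. Over the Linnell division ring, the augmentation ideals of $H$ and $L$ therefore span the same subspace, of dimension $\operatorname{rk}L$. Passing to cycles lowers this dimension by one.

### ℓ²-homology of Γ-sets

All homology below is reduced ℓ²-homology. We use additivity of dimension and weak exactness of Mayer–Vietoris sequences [Lü, Chapter 1].

A *Γ-set* will always have finitely many orbits and finitely presented stabilisers. For a Γ-set $Z$, choose a free cocompact Γ-complex $X_Z=\bigsqcup_{z\in Z}X_z$ with simply connected components. Take a forest if the stabilisers are free. Put
$$\mathcal H(Z)=H_1(X_Z)=\bigoplus_{z\in Z}\mathcal H_z,\qquad b(Z)=\dim_\Gamma\mathcal H(Z),$$
where the sum is a Hilbert sum. If the stabilisers are nontrivial and free, then $b(Z)=\sum_{z\in\Gamma\backslash Z}(\operatorname{rk}\Gamma_z-1)$.

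A Γ-map $f:Z'\to Z$ functorially induces a morphism $f_*$ taking $\mathcal H_z$ into $\mathcal H_{f(z)}$. If the stabilisers are free, we may take each $X_z$ to be a subtree of $X_{f(z)}$, and $\mathcal H_z$ is its space of ℓ²-cycles. In that case:

$$f_*\text{ is injective on the vectors supported on any set on which }f\text{ is injective.}\tag{2.1}$$

The Mayer–Vietoris sequence of the splitting shows that the kernel of
$$t_*-o_*:\mathcal H(E^+)\to\mathcal H(V)\tag{2.2}$$
has dimension $b_2^{(2)}(\Gamma)-\sum_{v\in\Gamma\backslash V}b_2^{(2)}(\Gamma_v)$. So (a) says exactly that (2.2) is injective.

**Lemma 2.** *Let $A\to B\leftarrow A'$ be maps of Γ-sets with free stabilisers, and let $P\subset A'\times_BA$ be a Γ-set. If $\mathcal H(A)\to\mathcal H(B)$ is injective, then so is $\mathcal H(P)\to\mathcal H(A')$.*

*Proof.* Let $p,q$ be the projections to $A',A$, and let $p_*c=0$. We may assume that $c$ is supported on one fibre of $p$. The vector $q_*c$ dies in $\mathcal H(B)$, so $q_*c=0$. Since $q$ is injective on the fibre, (2.1) gives $c=0$. ∎

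**Lemma 3.** *A map $f:Z'\to Z$ of Γ-sets with nontrivial free stabilisers factors as $Z'\twoheadrightarrow Z''\to Z$ with $b(Z'')\le\operatorname{rank}f_*$.*

*Proof.* Treat each orbit of $Z$ separately. Induction preserves dimension, so we may assume that Γ is free and $Z$ is a point. Represent $f$ by an immersion $Y\to R$, where $R$ is a rose and $Y$ is a finite graph with $k$ components, none a tree. Let $d=\operatorname{rank}f_*$.

Form $R^+$ by joining a new vertex to $R$ by $k$ edges. Form $Y^+$ by joining a new vertex to each component of $Y$ by one edge. This gives an immersion $Y^+\to R^+$ of connected graphs. In the $\pi_1R^+$-covers, the ℓ²-cycles of $Y$ have codimension $k-1$ in those of $Y^+$. So the map induced by $Y^+\to R^+$ has rank at most $d+k-1$.

By Jaikin-Zapirain's theorem, $Y^+$ lifts to a connected cover of $R^+$ whose fundamental group has rank at most $d+k$. Its image $N^+$ in this cover satisfies $-\chi(N^+)\le d+k-1$. The image $N$ of $Y$ is obtained from $N^+$ by deleting one vertex and $k$ edges, so $-\chi(N)\le d$. The factorisation $Y\to N\to R$ defines $Z''$. ∎

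## 3. An invariant measure

**In §§3–7 we assume that Γ is not hyperbolic and has no BS-pair, and we derive a contradiction.**

**Lemma 4.** *For every $m\geq1$ there are a path $p=(e_{-m},\dots,e_m)$ and $g\in\Gamma_p$ with $\max_\pm\|g\|_{e_{\pm m}}<3\|g\|_{e_0}$.*

*Proof.* Suppose this fails for some $m$. We verify the hypothesis of the combination theorem. Fix ρ. There are finitely many Γ-orbits of ρ-sections. So it suffices to consider pairs $x,gy$, where $x,y$ are fixed sections over a fixed path $p$ and $g$ ranges over $\Gamma_p$. Put $|g|_i=d(x_i,gx_i)$, so that $d(x_i,gy_i)=|g|_i+O(1)$.

Fix a basis of $\Gamma_p$. For each $g$ there is a word $h$ of length at most one such that $gh$ is cyclically reduced. If $gh\neq1$, its axis in $T_{e_0}$ passes within bounded distance of $x_0$. Hence
$$\max_\pm|g|_{\pm m}\ge\max_\pm\|gh\|_{e_{\pm m}}-O(1)\ge3\|gh\|_{e_0}-O(1)\ge3|g|_0-O(1).$$
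So Γ is hyperbolic, a contradiction. ∎

Let $\Omega_n=\bigsqcup_p\partial^2\Gamma_p$, the union being over paths $p=(e_0,\dots,e_n)$. Let $\alpha,\beta:\Omega_{n+1}\to\Omega_n$ delete the last and the first edge respectively. These maps are proper, by the third fact on quasiconvex subgroups.

Let Ω be the space of triples $\omega=((e_i)_{i\in\mathbb Z},\xi,\eta)$ consisting of a bi-infinite path and a pair $(\xi,\eta)$ lying, compatibly, in $\partial^2\Gamma_p$ for every finite subpath $p$. It is the inverse limit of the spaces $\Omega_{2n}$ under $\alpha\beta$. The action of Γ commutes with the shift σ, given by $e_i(\sigma\omega)=e_{i+1}(\omega)$. It also commutes with the reversal τ, given by $e_i(\tau\omega)=\bar e_{-i}(\omega)$. Neither map changes $(\xi,\eta)$.

**Proposition 5.** *There is a nonzero Radon measure μ on Ω invariant under Γ, σ and τ.*

*Proof.* For an edge ε of $T_e$, let $C_\varepsilon\subset\Omega_n$ be the compact open set on which $e_0=e$ and the line $(\xi,\eta)$ crosses ε. Define the mass of a Γ-invariant measure ν on $\Omega_n$ to be $\sum\nu(C_\varepsilon)$, summed over representatives of the finitely many orbits of pairs $(e,\varepsilon)$. The translates of these sets cover $\Omega_n$. So mass is weak-* continuous, and the invariant measures of mass at most one form a compact set.

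For $1\ne g\in\Gamma_p$ with fixed points $g^\pm$, put
$$[p;g]=\sum_{\gamma\in\Gamma/\langle g\rangle}\delta_{\gamma(p,g^-,g^+)}.$$
Its mass is $\|g\|_e$, where $e$ is the first edge of $p$.

Fix $\epsilon>0$ and apply Lemma 4 with $m$ large. Put $a_i=\|g\|_{e_i}$ and $s_k=\sum_{|i|\le k}a_i$. There is $1\le k\le m$ with $a_{-k}+a_k<\epsilon s_k$. Indeed, otherwise $s_k\ge(1+\epsilon)s_{k-1}$ for all such $k$, and so $6a_0>\epsilon(1+\epsilon)^ma_0$, which is false for large $m$. Since $s_k\le(2k+1)C^{2k}a_k$, we have $k\to\infty$ as $\epsilon\to0$. Set
$$\nu_n=\frac1{s_k}\sum_{i=-k}^{k-n}[e_i,\dots,e_{i+n};g].$$

Then $\nu_0$ has mass one and each $\nu_n$ has mass at most one. The differences $\nu_n-\alpha_*\nu_{n+1}$ and $\nu_n-\beta_*\nu_{n+1}$ each consist of one term of this sum, of mass at most $C^n\epsilon$. Let $\epsilon\to0$ along a diagonal subsequence. We obtain measures $\mu_n$ with $\mu_0\ne0$ and $\alpha_*\mu_{n+1}=\beta_*\mu_{n+1}=\mu_n$.

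By Kolmogorov's extension theorem, these define a measure on Ω invariant under Γ and σ. Adding its image under τ gives μ, because $\tau\sigma=\sigma^{-1}\tau$. ∎

From now on we ignore μ-null sets.

## 4. The measure is carried by subgroups of bounded rank

A *model* is a Γ-set $Z$ together with a Γ-map $e:Z\to E$ and a measurable equivariant map $z:\Omega\to Z$ such that:

* $e(z(\omega))=e_0(\omega)$;
* $\xi,\eta\in\partial\Gamma_{z(\omega)}$;
* every fibre of $z$ has positive measure.

The stabilisers of a model are nontrivial and free. We write $o(z),t(z)$ for the endpoints of $e(z)$. The basic example is the model $Y\subset E$ given by $\omega\mapsto e_0$.

A model $Z'$ *refines* $Z$ if the map $\Omega\to Z$ factors through $Z'$. Two models have a common refinement, consisting of the pairs that occur with positive measure. Similarly, for a model $Z$, let $Z_n$ be the set of values that
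$$u_n(\omega)=(z(\omega),z(\sigma\omega),\dots,z(\sigma^n\omega))$$
takes with positive measure. It is a model refining $Z$. In both constructions the stabilisers are intersections, and the facts on quasiconvex subgroups give finite generation, finiteness of the number of orbits, and the condition on $\xi,\eta$. Deleting the last or first entry gives surjections $\alpha,\beta:Z_{n+1}\to Z_n$.

Call $Z$ *tight* if $b(Z')\ge b(Z)$ for every refinement $Z'$. A *minimal refinement* of a model is a refinement with least $b$. It exists because $b$ is a nonnegative integer, and it is tight. A Γ-set $Z''$ that lies between two models, as in Lemma 3, is again a model. So Lemma 3 gives:

* **(M1)** If $Z'$ refines a tight model $Z$, then $\mathcal H(Z')\to\mathcal H(Z)$ has dense image.
* **(M2)** If $Z'$ is a minimal refinement of $Z$, then $\mathcal H(Z')\to\mathcal H(Z)$ is injective.

**Proposition 6.** *There is a tight model $Z$ with $b(Z_n)=b(Z)$ for all $n$.*

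It suffices to find a tight $Z$ with $b(Z_{n+1})\le b(Z_n)$ for all $n$.

*Proof in cases (a) and (b).* Every model is the disjoint union of a part over $E^+$ and a part over $E^-$. The two parts can be chosen independently, and τ exchanges their roles. So $Y$ has a minimal refinement $Z=Z^+\sqcup Z^-$ with an equivariant involution $z\mapsto\bar z$ covering $e\mapsto\bar e$. Put $r=b(Z)$. Then $b(Z^+)=r/2$, and $\mathcal H(Z^+)\to\mathcal H(E^+)$ is injective by (M2).

Define $f,f':Z_1\to Z$ by $f(z_0,z_1)=z_1$ and $f'(z_0,z_1)=\bar z_0$. Then $of=of'$, and $f'_*$ has dense image by (M1). Let
$$\pi:\mathcal H(Z)\to W=\mathcal H(Z)\big/\,\overline{\operatorname{im}(f_*-f'_*)}$$
be the quotient map. Define $\delta:\mathcal H(Z^+)\to W$ by $\delta c=\pi(\bar c-c)$.

**Step 1: $\dim W\ge r/2$.**

Assume (a). The map $o_*:\mathcal H(Z)\to\mathcal H(V)$ factors through $W$. Its composite with δ is the injection $\mathcal H(Z^+)\to\mathcal H(E^+)$ followed by (2.2). So δ is injective, which proves the inequality.

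Assume (b), with $\Gamma=\pi_1X$. Form $Q_0$ by attaching $X_{Z_1}\times[0,1]$ to $X_Z$ along $f$ and $f'$. Form $Q$ by attaching $X_{Z^+}\times[0,1]$ to $Q_0$ along $z\mapsto z$ and $z\mapsto\bar z$. This is a free cocompact 2-dimensional Γ-complex. All the forests involved have $H_0=0$, since their components are infinite. By Mayer–Vietoris, $W\to H_1(Q_0)$ is injective with dense image. It follows in the same way that $\dim H_1(Q)=\dim\operatorname{coker}\delta$, and that the connecting map $H_2(Q)\to\mathcal H(Z^+)$ has dense image in $\ker\delta$.

Map $Q$ equivariantly to a contractible tree of spaces $E\Gamma$, sending $Q_0$ into the vertex spaces according to $o$, and $X_{Z^+}\times[0,1]$ across the edge cylinders. Connecting maps are natural and $\mathcal H(Z^+)\to\mathcal H(E^+)$ is injective. Hence $H_2(Q)\to H_2(E\Gamma)$ has rank at least $\dim\ker\delta$.

For each component of $\Gamma\backslash Q$, take a finite presentation of its fundamental group. Represent the generators by loops in $X$, fill the relators with van Kampen diagrams, and fold. This gives a compact complex $N$ immersed in $X$, and a map $\Gamma\backslash Q\to N$ compatible with the homomorphisms to Γ. The map is bijective on components and $\pi_1$-surjective on each of them.

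Let $\tilde N$ be the induced Γ-cover. Then $H_1(Q)\to H_1(\tilde N)$ has dense image, and $H_2(Q)\to H_2(E\Gamma)$ factors through $H_2(\tilde N)$. The fundamental group of every component of $N$ has infinite image in Γ. Therefore nonpositive immersions gives
$$0\ge\chi(N)=\dim H_2(\tilde N)-\dim H_1(\tilde N)\ge\dim\ker\delta-\dim\operatorname{coker}\delta=\frac r2-\dim W.$$

**Step 2: random labels.**

Give $\Xi=[0,1]^V$ the product Lebesgue measure, which Γ preserves. For $x\in\Xi$, let $D_x$ be the operator on $\mathcal H(Z)$ that multiplies $\mathcal H_z$ by $x(t(z))$. Define
$$\Phi_x:\mathcal H(Z)\to W\oplus W,\qquad \Phi_xc=(\pi c,\pi D_xc).$$
We claim that $\Phi_x$ is injective for almost every $x$.

For $w=(z_0,z_1)\in Z_1$ and $c\in\mathcal H_w$,
$$\Phi_x(f_*c-f'_*c)=\bigl(0,\ [x(t(z_1))-x(o(z_0))]\,\pi f'_*c\bigr).$$
Paths are reduced, so $t(z_1)\ne o(z_0)$. Hence, almost surely, the scalar is nonzero for every $w$. Since $\pi f'_*$ has dense image, the closure of $\operatorname{im}\Phi_x$ contains $0\oplus W$. Since π is onto, $\Phi_x$ has dense image.

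Let $\mathcal M=L^\infty(\Xi)\rtimes\Gamma$, with its faithful trace. For a finitely generated Hilbert Γ-module $\mathcal K$, the space $L^2(\Xi;\mathcal K)$ with the diagonal Γ-action is a Hilbert $\mathcal M$-module of dimension $\dim_\Gamma\mathcal K$. As $\Phi_{\gamma x}\gamma=\gamma\Phi_x$, the direct integral of the $\Phi_x$ is an $\mathcal M$-morphism. It has dense image, its source has dimension $r$, and its target has dimension $2\dim W\ge r$. So its kernel is zero. That kernel is the direct integral of the kernels of the $\Phi_x$, and the claim follows.

**Step 3: $b(Z_{n+1})\le b(Z_n)$.**

For $u=(z_0,\dots,z_n)\in Z_n$ put $j(u)=\bar z_n$. Let
$$P=Z_{n+1}\sqcup\{(u,j(u)):u\in Z_n\}\subset Z_n\times Z,$$
with projections $p:P\to Z_n$ and $q:P\to Z$. The union is disjoint because paths are reduced.

We have $\pi q_*=\pi j_*p_*$. On the first part of $P$ this follows from $\pi f_*=\pi f'_*$, and on the second part $q=jp$. Let $D_x$ also multiply $\mathcal H_{(u,z)}$ by $x(t(z))$, and define
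$$\Psi_x:\mathcal H(P)\to\mathcal H(Z_n)\oplus\mathcal H(Z_n),\qquad\Psi_xc=(p_*c,p_*D_xc).$$
Then $\Phi_xq_*=(\pi j_*\oplus\pi j_*)\Psi_x$.

Suppose that $\Phi_x$ is injective and $\Psi_xc=0$. The part $c'$ of $c$ supported on any one fibre of $p$ also lies in $\ker\Psi_x$. So $q_*c'=0$, and $c'=0$ by (2.1). Thus $\Psi_x$ is almost surely injective. Taking $\mathcal M$-dimensions gives
$$b(Z_{n+1})+b(Z_n)=b(P)\le2b(Z_n).\qquad∎$$

*Proof in case (c).* Let $r_m$ be the value of $b$ on a minimal refinement of $Y_m$. This sequence is nondecreasing, and it is bounded by (c). Choose $m$ with $r_m=r_{m+1}=r$. Let $U$ be a minimal refinement of $Y_m$, and let $Z$ be a minimal refinement of $U_1$.

The model $U_1$ is obtained from $Y_{m+1}$ by twice passing to a subset of a fibre product with $U$ over $Y_m$. By (M2) and Lemma 2, both maps $\mathcal H(Z)\to\mathcal H(U_1)\to\mathcal H(Y_{m+1})$ are injective.

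Take a common refinement of $Z$ and of a minimal refinement of $Y_{m+1}$. Its map to $\mathcal H(Y_{m+1})$ has rank $b(Z)$ by (M1), and also has rank at most $r$. So $b(Z)\le r=b(U)$. The map $\mathcal H(Z)\to\mathcal H(U)$ has dense image by (M1), so it is injective.

Finally, $Z_{n+1}\subset Z_n\times_UZ$, where $Z_n\to U$ sends the last entry through $Z\to U_1\xrightarrow{\beta}U$. Lemma 2 gives $b(Z_{n+1})\le b(Z_n)$. ∎

Fix a model $Z$ as in Proposition 6 and put $r=b(Z)$. Hypotheses (a)–(c) are not used again in the proof of Theorem A. For $u\in Z_n$, let $\mu_u$ be the image in $\partial^2\Gamma_u$ of the restriction of μ to $\{u_n=u\}$. It is a nonzero current.

## 5. The stabilisers are not cyclic

**Lemma 7.** *For every $n$ and every $u\in Z_n$, the group $\Gamma_u$ is non-abelian.*

*Proof.* By (M1) and equality of dimensions, $\alpha_*:\mathcal H(Z_1)\to\mathcal H(Z)$ is injective. Let $w\ne w'$ be elements of $Z_1$ with $\alpha w=\alpha w'=z$. Then $\Gamma_w\cap\Gamma_{w'}$ is trivial or cyclic. Otherwise its minimal subtree in $X_z$ carries a nonzero ℓ²-cycle, and the difference of the copies of this cycle in $\mathcal H_w$ and $\mathcal H_{w'}$ lies in $\ker\alpha_*$.

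Call a triple $L=(z,\xi,\eta)$ with $(\xi,\eta)\in\partial^2\Gamma_z$ *ambiguous* if $(\xi,\eta)\in\partial^2\Gamma_w$ for two different $w\in\alpha^{-1}(z)$. Only finitely many orbits of pairs $(w,w')$ as above have nontrivial stabiliser, and those stabilisers are cyclic. So there are finitely many orbits of ambiguous triples.

Put $L_i(\omega)=(z(\sigma^i\omega),\xi,\eta)$ and $m(L)=\mu\{L_0=L\}$. Every orbit of triples has a representative lying over a fixed compact subset of $\Omega_0$, and distinct triples define disjoint events. Hence
$$\sum_{\text{orbits of }L}m(L)<\infty.\tag{5.1}$$

Suppose that some $\Gamma_u=\langle g\rangle$ is cyclic. For ω in the fibre of $u$, every finite subpath of ω is fixed by a power of $g$, and $\{\xi,\eta\}=\{g^-,g^+\}$. So each $L_i$ takes only countably many values on this fibre. We may therefore choose ω in the fibre with $m(L_i(\omega))>0$ for all $i$.

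The triples $L_i=L_i(\omega)$ lie in distinct orbits. Indeed, suppose $\gamma L_i=L_j$ with $i<j$. Let $h$ be a nontrivial power of $g$ fixing $e_i$ and $e_j$. Then $h$ and $\gamma h\gamma^{-1}$ have the same fixed points in $\partial\Gamma_{e_j}$, so they share a nontrivial power. Lemma 1(ii) gives a BS-pair.

Hence $L_i$ is not ambiguous for large $i$. For such $i$, the condition $L_0(\omega')=L_i$ forces $L_1(\omega')=L_{i+1}$. By σ-invariance, $m(L_{i+1})\ge m(L_i)>0$. This contradicts (5.1). ∎

## 6. An invariant free splitting

### Cuts

Let $K$ be a non-abelian free group of finite rank. A *free splitting* of $K$ is a minimal simplicial $K$-tree $S$ with trivial edge stabilisers, possibly a point. Edges have length one. The *natural edges* are the segments into which the branch points divide $S$. As $K$ is torsion-free, it acts freely on edges and on natural edges.

An edge of $S$ divides a vertex orbit, and hence $K$, into two parts. Their limit sets partition $\partial K$ into two nonempty clopen sets. We call this partition the *cut* of the edge. Equivalently, blow up the vertices of $S$ to obtain a free cocompact $K$-tree $\hat S$. The cut separates ξ from η exactly when the line $(\xi,\eta)$ in $\hat S$ crosses the edge.

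We use three standard facts.

* **(F1)** Two edges have the same cut exactly when they lie in the same natural edge. The cuts, with multiplicities, determine the translation length function. Hence they determine $S$ up to a unique equivariant isomorphism [CM].
* **(F2)** Let $K'\le K$ be finitely generated and non-abelian. An edge lies in the minimal $K'$-subtree exactly when its cut divides $\partial K'$ nontrivially. Its cut in that subtree is the restricted partition.
* **(F3)** If $S$ has $k$ orbits of natural edges, then $\sum(\operatorname{rk}K_v-1)\le\operatorname{rk}K-1-k/3$. The sum is over the orbits of vertices with nontrivial stabiliser. This follows from the Euler characteristic, since at most $2k/3$ orbits of branch points have trivial stabiliser.

A *splitting of level $n$* is a Γ-forest $S=\bigsqcup_{u\in Z_n}S_u$, with at least one edge, in which each $S_u$ is a free splitting of $\Gamma_u$. By (F1) we identify $S$ with a vector of nonnegative integers indexed by the Γ-orbits of pairs $(u,\text{cut})$. The coefficient of a cut is the length of its natural edge.

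The sum of the coefficients is $\operatorname{vol}S$, the number of orbits of edges. By (F3), $|\operatorname{supp}S|\le3r$. Every nonzero vector of nonnegative integers supported in $\operatorname{supp}S$ is again a splitting, obtained by collapsing and subdividing.

For $w\in Z_{n+1}$, let $(\alpha^*S)_w$ be the minimal $\Gamma_w$-subtree of $S_{\alpha w}$. Define $\beta^*S$ likewise. By (F2), $\alpha^*$ is a linear operator on vectors: it sends a cut of $\partial\Gamma_u$ to the sum of its nontrivial restrictions to the sets $\partial\Gamma_w$ with $\alpha w=u$. The same holds for $\beta^*$, and the two operators commute.

The *weight* of a cut of $\partial\Gamma_u$ is the $\mu_u$-measure of the compact set of pairs that it separates. Extend weight linearly to vectors. Since μ is σ-invariant, both $\alpha^*$ and $\beta^*$ preserve weight.

**Lemma 8.** *Every cut of a splitting has positive weight. Consequently $\alpha^*$ and $\beta^*$ kill no cut and do not decrease volume.*

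*Proof.* Suppose a cut at level $n$ has weight zero, and let $S$ be the splitting supported on its orbit with coefficient one. For almost every ω, the line $(\xi,\eta)$ in $\hat S_{u_n(\omega)}$ crosses no edge of $S$. So it lies over a single vertex $v(\omega)$ of $S$, and $\xi,\eta\in\partial\Gamma_{v(\omega)}$. The map $v$ defines a refinement of $Z$. By (F3) this refinement has $b<r$, contradicting tightness. ∎

### Finding an invariant splitting

Let $T$ be the splitting of level 0 in which $T_z$ is the minimal $\Gamma_z$-subtree of $T_{e(z)}$. Put $T^{a,b}=(\alpha^*)^a(\beta^*)^bT$. Its component over $u=(z_0,\dots,z_{a+b})$ is the minimal $\Gamma_u$-subtree of $T_{z_b}$.

**Lemma 9.** *$\operatorname{vol}T^{a,a}\to\infty$ as $a\to\infty$.*

*Proof.* Otherwise $\operatorname{vol}T^{a+1,a+1}=\operatorname{vol}T^{a,a}$ for some $a$. The natural map $T^{a+1,a+1}\to T^{a,a}$ is onto, by Lemma 8. The group Γ acts freely on both forests. The quotient graphs have the same number of edges and the same Euler characteristic $-r$. So the map is an isomorphism, and $\alpha\beta=\beta\alpha:Z_{2a+2}\to Z_{2a}$ is bijective.

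Since α and β are onto at every level, both maps $\alpha,\beta:Z_{2a+1}\to Z_{2a}$ are bijective. The Γ-equivariant permutation $s=\beta\alpha^{-1}$ of $Z_{2a}$ satisfies $u_{2a}(\sigma\omega)=s\,u_{2a}(\omega)$.

There are finitely many orbits, so $s^ku=\gamma u$ for some $u\in Z_{2a}$, $k\ge1$ and $\gamma\in\Gamma$. Since $\Gamma_{s^ku}=\Gamma_u$, the element γ normalises $\Gamma_u$. The map $\gamma^{-1}\sigma^k$ preserves μ and the fibre of $u$. Therefore the automorphism $g\mapsto\gamma^{-1}g\gamma$ of $\Gamma_u$ fixes the current $\mu_u$.

By Brinkmann's theorem, this automorphism has a nontrivial periodic conjugacy class. So there are $j\ge1$ and $g,h\in\Gamma_u$, with $g\neq1$, such that $\gamma^jh$ commutes with $g$. The element $\gamma^jh$ takes $u$ to $s^{jk}u$, so it is loxodromic. This is a BS-pair, a contradiction. ∎

**Lemma 10.** *There is a splitting $S$ with $\operatorname{supp}\alpha^*S=\operatorname{supp}\beta^*S$.*

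*Proof.* We first find $\kappa>1$, independent of $a$ and $b$, such that
$$\text{a cut with coefficient }l\ge\kappa\text{ in }T^{a,b+1}\text{ has coefficient at least }l/\kappa\text{ in }T^{a+1,b}.\tag{6.1}$$

Let $w=(z_0,\dots,z_{a+b+1})$ and $y=(z_b,z_{b+1})\in Z_1$. The two components over $w$ are the convex hulls of $\partial\Gamma_w$ in $(\beta^*T)_y$ and in $(\alpha^*T)_y$. These two ambient trees are free cocompact $\Gamma_y$-trees, so they are equivariantly quasi-isometric. The constants are uniform because $Z_1$ has finitely many orbits.

If a natural edge has cut $\{B,B'\}$, then its length is the distance between the hulls of $B$ and $B'$. Conversely, if those two hulls are disjoint in the other tree, then the bridge between them is a natural edge with that cut. Quasi-isometries of trees preserve hulls up to a uniformly bounded error. This proves (6.1).

Put $M=2^{3r}$. By Lemma 9 and the bound on supports, there are $a\ge M$ and a cut $c$ with coefficient at least $\kappa^M$ in $T^{a,a}$. By (6.1), $c\in\operatorname{supp}T^{a+i,a-i}$ for $0\le i\le M$. So the $M+1$ vectors
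$$x_i=(\alpha^*)^{M-i}(\beta^*)^ic$$
are all supported in $\operatorname{supp}T^{a+M,a}$, a set of size at most $3r$. Two of them, $x_i$ and $x_j$ with $i<j$, have the same support. Put
$$S=\sum_{k=i}^{j-1}(\alpha^*)^{M-1-k}(\beta^*)^kc.$$
This vector is nonzero and is supported in $\operatorname{supp}T^{a+M-1,a}$, so it is a splitting. The vectors $\alpha^*S=x_i+\dots+x_{j-1}$ and $\beta^*S=x_{i+1}+\dots+x_j$ have the same support. ∎

Let $S$ be any splitting as in Lemma 10, of level $n$. For $m\ge n$, the splittings $(\alpha^*)^a(\beta^*)^bS$ with $a+b=m-n$ all have the same support $I_m$. So $\alpha^*$ and $\beta^*$ define nonnegative integer matrices $A_m,B_m:\mathbb R^{I_m}\to\mathbb R^{I_{m+1}}$. Number the elements of each $I_m$ arbitrarily.

**Lemma 11.** *Only finitely many pairs $(A_m,B_m)$ occur.*

*Proof.* The matrices have at most $3r$ rows and columns, so it suffices to bound the column sums. Represent $c\in I_m$ by an edge ε of $((\beta^*)^{m-n}S)_u\subset S_{u'}$, where $u'$ consists of the last $n+1$ entries of $u$.

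The corresponding column sum of $A_m$ counts the extensions $(u,z)\in Z_{m+1}$ for which ε lies in the minimal $\Gamma_{(u,z)}$-subtree. For each such $z$, the edge ε also lies in $(\alpha^*S)_{(u',z)}$. These copies of ε in $\alpha^*S$ lie in distinct orbits, because ε has trivial stabiliser. So the column sum is at most $\operatorname{vol}\alpha^*S$. The argument for $B_m$ is symmetric. ∎

Call a splitting $S$ *invariant* if $\alpha^*S=\beta^*S$. We use the following fact twice. If a homogeneous integer linear system has a nonnegative real solution, then it has a nonnegative integer solution with the same support.

**Proposition 12.** *An invariant splitting exists.*

*Proof.* With the notation above, choose a pair $(A,B)$ that equals $(A_m,B_m)$ for infinitely many $m$. Let $m_0$ be one such index. The weights at levels $m_0$ and $m_0+1$ give strictly positive row vectors $y,y'$ with $y'A=y'B=y$.

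For any of these indices $m$, put $N=m-n$ and $v_i=(\alpha^*)^{N-i}(\beta^*)^iS$ for $0\le i\le N$. Then $Av_{i+1}=Bv_i$. Multiplying by $y'$ shows that $yv_i$ does not depend on $i$. After a common rescaling, all the $v_i$ lie in the compact simplex $\{v\ge0:yv=1\}$. Their average $\bar v$ lies there too, and
$$A\bar v-B\bar v=\frac{Av_0-Bv_N}{N+1}.$$

Letting $m\to\infty$ gives a nonzero $v\ge0$ with $Av=Bv$. We may take $v$ integral. Read as a vector in $\mathbb R^{I_{m_0}}$, it is an invariant splitting. ∎

For an invariant splitting $S$ of level $n$, and $m\ge n$, write $S^m=(\alpha^*)^{m-n}S$. It is invariant of level $m$.

**Lemma 13.** *There is an invariant splitting $S$ such that either*

* *(I) the length of the shortest natural edge of $S^m$ is unbounded in $m$; or*
* *(II) $\operatorname{vol}S^m$ is bounded in $m$.*

*Proof.* Choose an invariant $S$ that minimises $\liminf_m|\operatorname{supp}S^m|$, and suppose that both alternatives fail. Then $\operatorname{vol}S^m\to\infty$, and there is $D$ such that every $S^m$ has a coefficient in $[1,D]$. Call the corresponding cuts *short*.

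By Lemma 11 we can pass to a subsequence on which the pair $(A_m,B_m)=(A,B)$ and the set of short indices are constant, and $S^m/\operatorname{vol}S^m$ converges. The limit $v$ is nonzero, satisfies $Av=Bv$, and vanishes on the short indices. So at some level $m$ there is an invariant splitting $S'$ supported on cuts that have coefficient greater than $D$ in $S^m$.

Since $\alpha^*$ has nonnegative integer entries, for every $k\ge m$ each cut of $(S')^k$ has coefficient greater than $D$ in $S^k$. Hence $|\operatorname{supp}(S')^k|<|\operatorname{supp}S^k|$ for all $k\ge m$. This contradicts the choice of $S$. ∎

## 7. End of the proof of Theorem A

Take $S$ as in Lemma 13, of level $n$. Since $S^{m+1}=\alpha^*S^m=\beta^*S^m$, there are equivariant simplicial maps
$$\iota,\theta:S^{m+1}\to S^m.$$
They embed the component over $w$ as the minimal $\Gamma_w$-subtree of the component over $\alpha w$ and over $\beta w$ respectively. They commute, by the uniqueness in (F1).

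**Lemma 14.** *There is no path $Q$ in $S^{n+k}$, $k\ge1$, that has more than $\operatorname{vol}S^{n+k}$ edges and satisfies $\theta^kQ=\gamma\,\iota^kQ$ as oriented paths for some $\gamma\in\Gamma$.*

*Proof.* Suppose that $Q$ is such a path, lying over $w=(z_0,\dots,z_{n+k})$. Then $\gamma\alpha^kw=\beta^kw$, so $\gamma z_0=z_k$ and γ is loxodromic.

Two edges of $Q$ lie in the same orbit, say ε and $g\varepsilon$ with $1\ne g\in\Gamma_w$. Then
$$g\gamma\,\iota^k\varepsilon=g\,\theta^k\varepsilon=\theta^k(g\varepsilon)=\gamma\,\iota^k(g\varepsilon)=\gamma g\,\iota^k\varepsilon.$$
Edge stabilisers are trivial, so $g\gamma=\gamma g$. This is a BS-pair. ∎

We now construct such a path in each case of Lemma 13.

**Case (I).** Put $J=6r$ and $D=\operatorname{vol}S^{n+J}$. Choose $m\geq n$ so that every natural edge of $S^m$ has length greater than $D$. Let $P$ be a path of $D+1$ edges in $S^{m+J}$ that starts at a branch point.

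Each of the paths $P_i=\iota^{J-i}\theta^iP$, $0\le i\le J$, starts at a branch point of $S^m$. So it is an initial segment of an oriented natural edge. There are at most $6r$ orbits of oriented natural edges, so $P_j=\gamma P_i$ for some $i<j$ and $\gamma\in\Gamma$. Put $k=j-i$ and
$$Q=\iota^{\,m-n+J-j}\theta^iP\subset S^{n+k}.$$
Then $\iota^kQ=\iota^{m-n}P_i$ and $\theta^kQ=\iota^{m-n}P_j=\gamma\,\iota^kQ$. Since $\operatorname{vol}S^{n+k}\le D$, this contradicts Lemma 14.

**Case (II).** Let $D$ bound all the volumes $\operatorname{vol}S^m$. Let Λ be the set of pairs $(\omega,P)$, where $P$ is a path of $D+1$ edges in $S_{u_n(\omega)}$ whose cuts all separate ξ from η, oriented from ξ to η. Give Λ the product of μ and counting measure.

The group Γ acts freely on Λ. The path $P$ is determined by ω and its first edge, so the measure of $\Gamma\backslash\Lambda$ is at most the weight of $S$, which is finite.

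This measure is also positive. The current $\mu_u$ defines a finite shift-invariant measure on the bi-infinite reduced paths in the finite graph $\Gamma_u\backslash\hat S_u$. By Poincaré recurrence, almost every line that crosses one edge of $S_u$ crosses infinitely many. By Lemma 8, such lines have positive measure.

Let $(\omega,P)\in\Lambda$. By (F2), $P=\iota P'$ for a unique path $P'$ in the component of $S^{n+1}$ over $u_{n+1}(\omega)$. Define
$$\hat\sigma(\omega,P)=(\sigma\omega,\theta P').$$
This is a measure-preserving bijection of Λ that commutes with Γ. There are only countably many paths $P$. So Poincaré recurrence on $\Gamma\backslash\Lambda$ gives $(\omega,P)$, $k\ge1$ and γ with $\hat\sigma^k(\omega,P)=(\sigma^k\omega,\gamma P)$.

Write $P=\iota^kQ$, with $Q$ in the component of $S^{n+k}$ over $u_{n+k}(\omega)$. Then $\theta^kQ=\gamma\,\iota^kQ$, again contradicting Lemma 14.

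Thus (3) implies (1), and Theorem A is proved. ∎

## 8. Proof of Corollary B

Finitely generated subgroups of free groups are quasiconvex, so (i) is immediate.

For (ii) we verify (a). Orient the edges so that $o:E^+\to V$ corresponds to the inclusion $A\le F$. Since $A$ is compressed, Jaikin-Zapirain's theorem shows that $o_*:\mathcal H(E^+)\to\mathcal H(V)$ is injective.

Let $h:V\to\mathbb Z$ be a height function, with $h(t(e))=h(o(e))+1$ for $e\in E^+$. For a complex number ζ of modulus one, put $N_\zeta=\ker(\zeta t_*-o_*)$. Multiplying each $\mathcal H_e$ by $\zeta^{h(o(e))}$ carries $N_1$ unitarily onto $N_\zeta$. It does not change the diagonal entries of the orthogonal projection in the basis of edges of $X_{E^+}$. So all the $N_\zeta$ have the same dimension.

These subspaces are linearly independent. Indeed, suppose $\sum c_j=0$ with $c_j\in N_{\zeta_j}$ and the $\zeta_j$ distinct. Applying $t_*$ gives $o_*\sum\zeta_j^{-1}c_j=0$, so $\sum\zeta_j^{-1}c_j=0$. Repeating this and using the Vandermonde determinant gives $c_j=0$ for all $j$.

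Hence $k\dim N_1\le b(E^+)$ for every $k$. So $N_1=0$, the map (2.2) is injective, and Theorem A applies. ∎
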